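# Numerical and cohomological equivalence on products of varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

Let $K$ be a field finitely generated over $\mathbb F_p$, possibly finite. Let $\overline K$ be an algebraic closure and put $\Gamma=\operatorname{Aut}(\overline K/K)$. *Varieties* are smooth, projective and geometrically connected, and are defined over $K$ unless another field is named. For a prime $\ell\ne p$ we write $H^i(X)=H^i_{\text{ét}}(X_{\overline K},\mathbb Q_\ell)$.

Grothendieck's standard conjecture $D_\ell(X)$ asserts that every numerically trivial cycle on $X_{\overline K}$ has class zero in $H^\bullet(X)$. Clozel [3] proved it for abelian varieties over finite fields, for a set of $\ell$ of positive density. For abelian varieties it now holds for every $\ell$ and over every field. This follows from OpenAI's recent proof of the Hodge conjecture for CM abelian varieties [20] and a theorem of Milne [17]; see the report [18]. These results concern only motives of abelian type.

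We prove the conjecture for products whose factors need not be of abelian type, with a hypothesis on each factor separately.

Call a representation of $\Gamma$ *multiplicity free* if its Jordan–Hölder factors over $\overline{\mathbb Q}_\ell$ are pairwise non-isomorphic. For finite $K$, this says that Frobenius has distinct eigenvalues. Call $X$ *admissible* if one of the following holds for some prime $\ell_0\neq p$.

- **(a)** $X$ is a curve or an abelian variety.
- **(b)** $X$ is a surface, and the orthogonal complement $T(X)\subset H^2(X)$ of the divisor classes of $X_{\overline K}$ is multiplicity free.
- **(c)** $X$ satisfies the Lefschetz standard conjecture, and each primitive space $P^i(X)$ is multiplicity free.
- **(d)** $\Gamma$ acts semisimply on $H^\bullet(X)$, and the Tate conjecture holds for $X\times X$ over $K$ in all codimensions.

**THEOREM 1.** *Let $X_1,\dots,X_r$ be admissible. There is a set $\mathcal L$ of primes, of positive natural density, such that $D_\ell(X_1^{n_1}\times\dots\times X_r^{n_r})$ holds for all $\ell\in\mathcal L$ and all $n_1,\dots,n_r\ge0$.*

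In particular, the Tate conjecture with semisimplicity for the square of a variety implies conjecture $D$ for all its powers, at these primes.

The proof of Theorem 1 does not use [20]. With [20] we obtain a sharper statement. The *constituents* of $X$ are the Jordan–Hölder factors of $T(X)$ in case (b), and those of the $P^i(X)$ in cases (c) and (d). There are none in case (a). Let $E$ be the Galois closure of the field generated by the coefficients of the Frobenius polynomials of the constituents of the $X_j$. It is a totally real or CM number field (§3).

**THEOREM 2.** *Suppose that $\ell\ne p$ and that some place of $E$ above $\ell$ is fixed by complex conjugation. Then $D_\ell(X_1^{n_1}\times\dots\times X_r^{n_r}\times A)$ holds for all $n_j\geq 0$ and every abelian variety $A$ over $\overline K$. If every constituent is self-dual up to Tate twist, this applies to every $\ell\ne p$.*

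Below, complete intersections are taken in projective space. For such an $X$ of dimension $d\neq2$ we put $T(X)=P^d(X)$.

**COROLLARY 1.** *Let $K$ be finite. Let $X$ be a product of curves, abelian varieties, K3 surfaces, and surfaces or complete intersections $Y$ such that Frobenius has distinct eigenvalues on $T(Y)$. Then $D_\ell(X)$ holds for a set of $\ell$ of positive density.*

**COROLLARY 2.** *The same conclusion holds for every product of ordinary K3 surfaces and abelian varieties over any algebraically closed field of odd characteristic.*

**COROLLARY 3.** *Let $X$ be a product of abelian varieties and of surfaces or complete intersections $Y$ with $T(Y)$ absolutely irreducible. Then $D_\ell(X)$ holds for every $\ell\ne p$.*

*Proof of Corollaries 1 and 3.* Complete intersections satisfy the Lefschetz standard conjecture [14], and their primitive cohomology lies in degrees $0$ and $d$. A K3 surface over a finite field satisfies (d). Indeed, Frobenius is semisimple by the Kuga–Satake construction [4], and the Tate conjecture for its square is a theorem of Ito, Ito and Koshikawa [9]. Theorem 1 now gives Corollary 1. An absolutely irreducible $T(Y)$ is its own unique constituent, and it is self-dual by cup product. So Theorem 2 gives Corollary 3. ∎

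The Tate conjecture is not known for these products. Suppose for example that $Y$ is a surface over a finite field. Honda–Tate theory provides an abelian variety $A$ whose $H^2$ contains all the Frobenius eigenvalues of $T(Y)$. The algebraicity of the resulting Tate classes on $Y\times A$ is open in general. We make no assumption on multiplicative relations between eigenvalues.

The classical route to conjecture $D$ is the positivity of the intersection form. It is the route of [17], of Ancona's work on abelian fourfolds [1], and of the work of Ito, Ito and Koshikawa on self-products of a K3 surface [10]. We use instability instead. Every complete contraction of a numerically trivial class vanishes, so the class is an unstable tensor for a classical group. Kempf's theorem attaches a canonical isotropic flag to the space of such classes, and $\Gamma$ must preserve that flag. For suitable $\ell$ no such flag exists.

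The choice of primes by complex conjugation is Clozel's [3]. The use of classical invariant theory follows Milne's treatment of Lefschetz classes [16]. The relation between numerical equivalence and invariant theory appears in work of André–Kahn [2] and O'Sullivan [21]. Using the uniqueness of Kempf's flag to obtain invariance is a familiar device, as in [22].

Conjecture $D$ for arbitrary varieties is not proved here. In §4 we explain where the argument stops.

## 1. Generalities on null classes and pieces

Fix an isomorphism $\mathbb Q_\ell(1)\cong\mathbb Q_\ell$ of vector spaces. Let $\mathcal A(Y)\subset H^\bullet(Y)$ be the $\mathbb Q_\ell$-span of the classes of cycles on $Y_{\overline K}$. A *correspondence* is a map $H^\bullet(Y)\to H^\bullet(Y')$ induced by an element of $\mathcal A(Y\times Y')$. A *rational* correspondence is given by a cycle with rational coefficients, and therefore acts for every $\ell$.

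Call $z\in\mathcal A(Y)$ *null* if $\int zt=0$ for all $t\in\mathcal A(Y)$.

**LEMMA 1.1.** *The null classes form a graded $\Gamma$-stable subspace. They are preserved by correspondences and by external products with algebraic classes. Conjecture $D_\ell(Y)$ holds if and only if $0$ is the only null class on $Y$.*

*Proof.* The group $\Gamma$ permutes the cycle classes up to scalars and preserves the pairing up to a scalar. This gives the first assertion. The second follows from the projection formula.

A numerically trivial cycle has a null class. Conversely, assume $D_\ell(Y)$. Cycles forming a basis modulo numerical equivalence then span $\mathcal A(Y)$. Their intersection matrix is invertible, so no nonzero class is null. ∎

We shall use the following theorem of Katz and Messing [12], extended from finite fields by specialization.

**(KM)** *The characteristic polynomial on $H^i(Y)$ of a rational self-correspondence of degree $0$ has rational coefficients and is independent of $\ell\ne p$.*

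A *piece* $V$ consists of a variety $Y$ of dimension $d$, an ample class $h$, an integer $i\le d$, and a rational self-correspondence $e$ of degree $0$, all defined over $K$. We require that, for every $\ell\ne p$, $e$ act on $H^i(Y)$ as an idempotent and that the form
$$\langle x,y\rangle=\int x\,y\,h^{d-i}$$
be nondegenerate on $V_\ell=eH^i(Y)$. This form is $(-1)^i$-symmetric. It is $\Gamma$-equivariant as a map to $\mathbb Q_\ell(-i)$.

We consider two types of pieces.

- *Type I:* for some $\ell_0$, $V_{\ell_0}$ is multiplicity free.
- *Type II:* for some $\ell_0$, $V_{\ell_0}$ is semisimple, and $\operatorname{End}_\Gamma(V_{\ell_0})$ is spanned by maps $eue$, with $u$ a rational correspondence over $K$.

Let $V_1,\dots,V_s$ be pieces on varieties $Y_1,\dots,Y_s$, and let $B$ be a variety. We say that $X$ is *spanned by the $V_j$ and $B$* if, for each $\ell$, the identity of $H^\bullet(X)$ is a finite sum $\sum_a g_af_a$ of composites of correspondences, where each $f_a$ has its image in a subspace
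$$(1.1)\qquad V_{j_1,\ell}\otimes\dots\otimes V_{j_n,\ell}\otimes H^\bullet(B^m)\ \subset\ H^\bullet(Y_{j_1}\times\dots\times Y_{j_n}\times B^m).$$
The integers $n,m\geq0$ and the indices may depend on $a$.

A product of varieties spanned by the same data is again spanned by them. Also, if $\pi:Y'\to Y$ is a surjective morphism over $\overline K$, then $\pi^*$ has a left inverse which is a correspondence. It is a multiple of $x\mapsto\pi_*(h^kx)$, where $h$ is ample and $k=\dim Y'-\dim Y$. So $B$ may be replaced by any variety that surjects onto it.

**LEMMA 1.2.**

(i) *Every abelian variety over $\overline K$ is a quotient of one defined over $K$.*

(ii) *An admissible variety is spanned by an abelian variety and finitely many pieces of type I or II, whose Jordan–Hölder factors are its constituents.*

(iii) *An abelian variety over $K$ is spanned by a point and one piece of type II.*

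*Proof.* (i) A Frobenius twist of the variety is isogenous to it and is defined over a finite separable extension of $K$. Take the Weil restriction of that twist.

(ii) In case (a), use the variety itself or its Jacobian.

In case (b), let $(D_k)$ and $(D_k')$ be dual bases of $\mathrm{NS}(X_{\overline K})_{\mathbb Q}$. The Galois average of $\Delta-\sum D_k\times D'_k$ induces on $H^2$ the orthogonal projection onto $T(X)$. Thus $T(X)$ is a piece of type I. By Murre's decomposition [19], the motive of $X_{\overline K}$ is the sum of this transcendental part, Tate motives, and twists of $h^1$ of the Picard variety. Apply (i).

In cases (c) and (d), let $d=\dim X$ and let $L$ be multiplication by $h$. For $i\le d$, some rational correspondence $\theta_i$ induces an isomorphism $H^{2d-i}\to H^i$ at $\ell_0$. In case (d) this holds because $(L^{d-i})^{-1}$ is a Tate class and invertibility is an open condition on the coefficients.

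By (KM) and the Cayley–Hamilton theorem, we may multiply $\theta_i$ by a polynomial in $\theta_iL^{d-i}$ so that it induces $(L^{d-i})^{-1}$ for every $\ell$. After averaging, it is defined over $K$. Hence the Lefschetz standard conjecture holds for all $\ell$. The Künneth and Lefschetz decompositions are then given by correspondences [14], so $X$ is spanned by the $P^i(X)$ and a point.

These spaces are pieces. Take $e=1$ for $i\le1$ and $e=1-L\theta_{i-2}L^{d-i+1}$ for $i\ge2$. The form is nondegenerate by the hard Lefschetz theorem [5]. The pieces are of type I in case (c) and of type II in case (d).

(iii) Let $B$ be a nonzero abelian variety. Choose a smooth complete intersection curve $C\subset B$ over $K$, using Poonen's form of Bertini's theorem if $K$ is finite. Over $\overline K$, a power of $C$ surjects onto $B$. So $B$ is spanned by the piece $H^1(C)$. This piece is of type II by the theorems of Tate, Zarhin and Mori on endomorphisms of abelian varieties; see [23]. ∎

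## 2. Contraction of algebraic cycles

We begin with linear algebra over a field $F$ of characteristic $0$. Let $V_1,\dots,V_s$ be finite-dimensional representations of a group $\Gamma$. Suppose that each carries a nondegenerate symmetric or alternating form, preserved by $\Gamma$ up to scalars. Let $\mathfrak E_j\subset\operatorname{End}_\Gamma(V_j)$ be a semisimple subalgebra that contains $1$ and is stable under adjunction.

A *complete contraction* on a tensor product of copies of the $V_j$ is a linear form obtained as follows. Partition the factors into pairs having the same index $j$. On each pair take a form $x\otimes y\mapsto\langle ux,y\rangle$ with $u\in\mathfrak E_j$, and multiply the results.

**PROPOSITION 2.1.** *Assume that no $V_j$ has a nonzero totally isotropic subspace stable under both $\Gamma$ and $\mathfrak E_j$. Let $T=V_{j_1}\otimes\dots\otimes V_{j_n}$, and let $U\subset T$ be a nonzero $\Gamma$-stable subspace. Then, for some $m\ge1$, a complete contraction of $T^{\otimes m}$ is nonzero on $U^{\otimes m}$.*

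*Proof.* Let $G_j$ be the algebraic group of isometries of $V_j$ commuting with $\mathfrak E_j$. Put $G=\prod G_j$.

*Step 1: the invariants of $G$.* Over $\overline F$, write
$$V_j\otimes\overline F=\bigoplus_a S_a\otimes W_a,\qquad \mathfrak E_j\otimes\overline F=\prod_a\operatorname{End}(S_a).$$
The commutant $\prod_a\operatorname{End}(W_a)$ is stable under adjunction, which permutes its factors by an involution $a\mapsto a^*$. A pair $a\ne a^*$ contributes a factor $GL(W_a)$ to $G_j$, acting on $W_{a^*}$ by the contragredient representation. An index $a=a^*$ contributes a full orthogonal group $O(W_a)$ or a symplectic group $Sp(W_a)$.

Thus $G$ is reductive, and the $W_a$ are irreducible and pairwise non-isomorphic $G_j$-modules. It follows that the invariant bilinear forms on $V_j\otimes\overline F$ are the forms $\langle ux,y\rangle$ with $u\in\mathfrak E_j\otimes\overline F$. There is no nonzero invariant pairing between $V_j$ and $V_{j'}$ for $j\ne j'$, because $-1\in G_j$.

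The first fundamental theorem for $GL$, $O$ and $Sp$ says that invariant multilinear forms are spanned by products of invariant bilinear forms. Therefore the complete contractions span the $G$-invariant linear forms on $T^{\otimes m}\otimes\overline F$.

*Step 2: instability.* Suppose that all complete contractions vanish on all the $U^{\otimes m}$ with $m\geq1$. Let $x=(x_1,\dots,x_t)\in T^{\oplus t}$ be a basis of $U$. By polarization and Step 1, every homogeneous $G$-invariant polynomial of positive degree on $T^{\oplus t}$ vanishes at $x$.

The same holds for a homogeneous invariant $f$ of positive degree for the identity component $G^\circ$. Indeed, $f$ is a root of $\prod_{g\in G/G^\circ}(\tau-gf)$, and the non-leading coefficients of this polynomial in $\tau$ vanish at $x$. Hence $0$ lies in the closure of the orbit $G^\circ x$.

*Step 3: the flag.* Let $\lambda$ be a nontrivial cocharacter of $G^\circ_{\overline F}$. Let $\mu(\lambda)$ be the largest integer such that $U\otimes\overline F$ lies in the sum of the weight spaces of weight at least $\mu(\lambda)$. Let $\|\lambda\|^2$ be the sum of the squares of the weights of $\lambda$ on $\bigoplus V_j$.

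Since $x$ is nonzero and unstable, Kempf's theorem [13, Theorems 3.4 and 4.2] gives three facts:

- The function $\mu(\lambda)/\|\lambda\|$ attains a positive maximum.
- The indivisible cocharacters attaining it all define the same parabolic subgroup, and are conjugate under it.
- One of them is defined over $F$.

Let $\lambda$ be such a cocharacter over $F$. Let $N_j\subset V_j$ be the sum of its weight spaces of positive weight. By the second fact, every indivisible maximizer gives the same subspaces $N_j\otimes\overline F$.

An element $\gamma\in\Gamma$ normalizes $G^\circ$ in $GL(\bigoplus V_j)$ and preserves $U$. So conjugation by $\gamma$ preserves both $\mu$ and $\|\cdot\|$. Thus $\gamma\lambda\gamma^{-1}$ is again an indivisible maximizer, and $\gamma N_j=N_j$.

Since $\lambda$ takes values in $G$, the subspace $N_j$ is also $\mathfrak E_j$-stable and totally isotropic. By hypothesis $N_j=0$. The weights on $V_j$ are symmetric about $0$, so they all vanish. Then $\lambda$ is trivial, a contradiction. ∎

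We return to cycles. Call a piece $V$ *anisotropic at $\ell$* if there is an algebra $\mathfrak E\subset\operatorname{End}_\Gamma(V_\ell)$ as above, consisting of restrictions of correspondences, such that $V_\ell$ has no nonzero totally isotropic subspace stable under $\Gamma$ and $\mathfrak E$.

**PROPOSITION 2.2.** *Let $V_1,\dots,V_s$ be pieces anisotropic at $\ell$, let $T=V_{j_1,\ell}\otimes\dots\otimes V_{j_n,\ell}$, and let $Y$ be any variety. If $T\otimes H^\bullet(Y)$ contains a nonzero null class, then some power of $Y$ carries a nonzero null class.*

*Proof.* Let $U\subset T$ be the span of the vectors $(1\otimes\xi)(z)$. Here $z$ runs over the homogeneous null classes in $T\otimes H^\bullet(Y)$, and $\xi$ over the linear forms on $H^\bullet(Y)$. By Lemma 1.1, $U$ is nonzero and $\Gamma$-stable.

Proposition 2.1 and multilinearity give a complete contraction $\varphi$ and vectors $x_k=(1\otimes\xi_k)(z_k)$ with
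$$\varphi(x_1\otimes\dots\otimes x_m)\ne0 .$$
The external product $z_1\times\dots\times z_m$ is null. Each form $\langle ux,y\rangle$ occurring in $\varphi$ is induced by a correspondence: apply $u$, restrict to the diagonal, multiply by a power of $h$, and push forward to a point.

After permuting factors, we may therefore apply $\varphi\otimes1$ to the external product. The result is a null class $y\in H^\bullet(Y^m)$. All the tensor factors involved are homogeneous, so the permutations contribute only an overall sign. Hence
$$(\xi_1\otimes\dots\otimes\xi_m)(y)=\pm\,\varphi(x_1\otimes\dots\otimes x_m)\ne0. \qquad ∎$$

**COROLLARY 2.3.** *Suppose that $X$ is spanned by a variety $B$ and by pieces anisotropic at $\ell$. If $D_\ell$ holds for all powers of $B$, then it holds for $X$.*

*Proof.* By Proposition 2.2, no space (1.1) contains a nonzero null class. If $z$ is null on $X$, then each $f_a(z)$ is null, hence zero. Thus $z=\sum g_af_a(z)=0$. ∎

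## 3. The choice of primes; proof of the theorems

Let $V=(Y,h,i,e)$ be a piece of type I or II, and let $\ell_0$ be the prime in that definition. Spread the data out over a smooth connected $\mathbb F_p$-scheme $S$ with function field $K$. Then the $V_\ell$ are representations of $\pi_1(S)$.

Let $s$ be a closed point, with residue field of order $q_s$. By (KM), the polynomial of the geometric Frobenius at $s$ on $V_\ell$ is rational and independent of $\ell$. Its roots $\alpha$ are Weil numbers. They are units away from $p$ and satisfy
$$(3.1)\qquad \bar\alpha=q_s^{\,i}/\alpha .$$

Regard $\overline{\mathbb Q}$ as a subfield of $\mathbb C$, and embed it in $\overline{\mathbb Q}_{\ell_0}$. Let $W_1,\dots,W_t$ be the distinct Jordan–Hölder factors of $V_{\ell_0}\otimes\overline{\mathbb Q}_{\ell_0}$. Let $m_a$ be their multiplicities and $P_{a,s}\in\overline{\mathbb Q}[\tau]$ their Frobenius polynomials.

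We use the following theorem of Deligne [6] and Drinfeld [7], which rests on L. Lafforgue's work.

*Consider a lisse sheaf on $S$ whose Frobenius eigenvalues are algebraic numbers and units away from $p$. The coefficients of its Frobenius polynomials generate a number field. For every $\ell\ne p$ and every embedding $\iota:\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$, there is a semisimple lisse $\overline{\mathbb Q}_\ell$-sheaf whose Frobenius polynomials are their images under $\iota$.*

This second sheaf is called the *companion* of the first. When $K$ is finite the statement is elementary.

Let $E_V$ be the Galois closure of the field generated by the coefficients of the $P_{a,s}$. It is a number field contained in a compositum of CM fields. So complex conjugation $c$ is central in $\operatorname{Gal}(E_V/\mathbb Q)$.

**LEMMA 3.1.** *The companions $W_{a,\iota}$ of the $W_a$ are irreducible and pairwise non-isomorphic. They are the Jordan–Hölder factors of $V_\ell\otimes\overline{\mathbb Q}_\ell$, with multiplicities $m_a$. The condition defining type I, or type II, holds for every $\ell\ne p$.*

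*Proof.* By Chebotarev's theorem, a semisimple sheaf is determined by its Frobenius polynomials. If $W_{a,\iota}$ decomposed, the companions of its summands would decompose $W_a$. This proves the first two assertions and the case of type I.

Suppose that $V$ is of type II, and put $M=\sum m_a^2$. Choose rational correspondences $u_1,\dots,u_M$ over $K$ such that the $eu_ke$ form a basis of $\operatorname{End}_\Gamma(V_{\ell_0})$. This algebra is semisimple, so the matrix of traces
$$\operatorname{Tr}\bigl(eu_keu_{k'}e\mid H^i(Y)\bigr)$$
is invertible. By (KM) it is independent of $\ell$. Hence the $eu_ke$ are linearly independent on every $V_\ell$.

Put $\overline V=V_\ell\otimes\overline{\mathbb Q}_\ell$. Dévissage in the first variable gives
$$M\le\dim\operatorname{Hom}_\Gamma(\overline V,\overline V)\le\sum_a m_a\dim\operatorname{Hom}_\Gamma(W_{a,\iota},\overline V)\le\sum_a m_a^2=M .$$
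All these inequalities are equalities. The first shows that the $eu_ke$ span $\operatorname{End}_\Gamma(V_\ell)$. The last shows that $\overline V$ equals its socle, so it is semisimple. ∎

**PROPOSITION 3.2.** *If $\ell\ne p$ and $c$ fixes a place of $E_V$ above $\ell$, then $V$ is anisotropic at $\ell$.*

*Proof.* Take $\mathfrak E=\mathbb Q_\ell$ in type I and $\mathfrak E=\operatorname{End}_\Gamma(V_\ell)$ in type II. By Lemma 3.1 this algebra is semisimple and consists of restrictions of correspondences. It is stable under adjunction because $\Gamma$ acts by similitudes.

Let $N\subset V_\ell$ be stable under $\Gamma$ and $\mathfrak E$. Then $N$ and $V_\ell/N$ have no Jordan–Hölder factor in common over $\overline{\mathbb Q}_\ell$. In type I this is immediate. In type II, a common factor would give a nonzero $\Gamma$-map from $N$ to a stable complement, and hence an element of $\mathfrak E$ not preserving $N$.

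Choose $\iota$ inducing the place fixed by $c$. There is then $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}_\ell/\mathbb Q_\ell)$ with $\sigma\iota=\iota c$ on $E_V$. By (3.1), the $\sigma$-conjugate of $W_{a,\iota}$ has the same Frobenius polynomials as $W_{a,\iota}^\vee(-i)$. So these two representations are isomorphic.

Now suppose that $N$ is nonzero and totally isotropic, and let $W$ be one of its Jordan–Hölder factors. Since $N$ is defined over $\mathbb Q_\ell$, the conjugate $W^\vee(-i)$ is also a factor of $N$. On the other hand, it is a factor of
$$N^\vee(-i)\cong V_\ell/N^\perp ,$$
which is a quotient of $V_\ell/N$. This is a contradiction. ∎

*Proof of Theorem 1.* By Lemma 1.2(ii), there are pieces $V_1,\dots,V_s$ of type I or II and an abelian variety $B$ that span all the $X_j$. They therefore span all products of the $X_j$. By Lemma 1.2(iii), all powers of $B$ are spanned by a point and one further piece $V_0$ of type II.

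Let $E'$ be the compositum of $E_{V_0},\dots,E_{V_s}$. Let $\mathcal L$ be the set of primes $\ell\ne p$ lying below a place of $E'$ fixed by $c$. By Chebotarev's theorem, $\mathcal L$ has a natural density, which is at least $1/[E':\mathbb Q]$.

For $\ell\in\mathcal L$, all the pieces are anisotropic by Proposition 3.2. Corollary 2.3, applied to $V_0$ and a point, gives $D_\ell$ for the powers of $B$. Applied to $V_1,\dots,V_s$ and $B$, it gives the theorem. ∎

*Proof of Theorem 2.* The field $E$ is the compositum of $E_{V_1},\dots,E_{V_s}$, so these pieces are anisotropic at $\ell$. By Lemma 1.2(i) we may assume that $A$ is defined over $K$, since pullback by a surjection is injective and preserves null classes. The product is then spanned by $V_1,\dots,V_s$ and $B\times A$.

Milne [17] shows that the Hodge conjecture for complex CM abelian varieties implies $D_\ell$ for all abelian varieties over $\overline K$ and all $\ell\ne p$. That hypothesis is the main theorem of [20]. So Corollary 2.3 applies.

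If all constituents are self-dual, their Frobenius polynomials are real by (3.1). As $c$ is central, it then acts trivially on $E$ and fixes every place. ∎

*Proof of Corollary 2.* The factors descend to a finitely generated field $K$, and extension of an algebraically closed field adds no cycle classes. It suffices to show that an ordinary K3 surface $X$ over $K$ satisfies (b).

Spread $X$ out over $S$ with ordinary fibres. At a closed point $s$, the Frobenius polynomial on $H^2$ has exactly one root that is a unit in $\overline{\mathbb Q}_p$. All its other roots are divisible by $q_s$.

Suppose that a factor $W$ of $T(X)$ occurs at least twice, and let $\alpha$ be an eigenvalue of Frobenius at $s$ on $W$. Every conjugate of $\alpha$ is a multiple root of the Frobenius polynomial, so none is the unit root. Thus $\alpha/q_s$ is an algebraic integer all of whose conjugates have absolute value $1$. It is therefore a root of unity. Its order is bounded independently of $s$, because its degree is at most $22$.

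By Chebotarev's theorem, $\Gamma$ has only finitely many traces on the irreducible representation $W(1)$. By Burnside's theorem its image is finite. After a finite extension of $K$, the trivial representation is thus a factor of $T(X)(1)$.

The geometric fundamental group acts semisimply on $T(X)$ [5]. So Frobenius has eigenvalue $1$ on the geometric invariants of $T(X)(1)$, and $T(X)(1)^\Gamma\ne0$. The Tate conjecture holds for K3 surfaces over finitely generated fields of odd characteristic [15]. Hence $T(X)$ meets the span of the divisor classes nontrivially. This is impossible, since the intersection form is nondegenerate on that span. ∎

## 4. Relation with other conjectures

Clozel observed that independence of $\ell$ would remove the restriction on the primes in his theorem [3, §4]. The same is true here, and part of that independence follows from Theorem 1.

**PROPOSITION 4.1.** *Let $X$ be a product as in Theorem 1.*

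(i) *A cycle on $X_{\overline K}$ whose class vanishes for one prime different from $p$ has vanishing class for every $\ell\in\mathcal L$.*

(ii) *Cohomological equivalence on $X$ is independent of $\ell\ne p$ if and only if $D_\ell(X)$ holds for all $\ell\ne p$.*

(iii) *For $\ell\in\mathcal L$, the tensor category of $\ell$-adic homological motives over $\overline K$ generated by $X_1,\dots,X_r$ is abelian and semisimple.*

*Proof.* A cycle with vanishing class for one prime is numerically trivial. Together with Theorem 1, this gives (i) and (ii). The category in (iii) coincides with the corresponding category of numerical motives, which is semisimple by Jannsen's theorem [11]. ∎

Proposition 2.2 also says something about an arbitrary variety $X$ and an arbitrary $\ell\neq p$. Let $i\le\dim X$. If $H^i(X)^{\otimes n}$ contains a nonzero null class, then $H^i(X)$ contains a nonzero totally isotropic subspace stable under $\Gamma$. Indeed, otherwise the piece $H^i(X)$ would be anisotropic with $\mathfrak E=\mathbb Q_\ell$, and a point would carry a nonzero null class.

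Such subspaces do exist in two situations, and these mark the limits of the proof.

- If $\ell$ splits completely in $E$ and some constituent is not self-dual, its isotypic component is isotropic. This is why Theorem 1 is not obtained for all $\ell$.
- A repeated constituent can give stable isotropic subspaces. We exclude them only when the endomorphisms of its multiplicity space are known to be algebraic.

Finally, the argument gives nondegeneracy of the intersection form on algebraic classes, but not its signature. It therefore does not prove the standard conjecture of Hodge type [8] for these products.
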